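# Linear Programming in the Bit Complexity of Matrix Multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interior point methods solve a linear program of dimension $n$ and bit parameter $L$ in $O(L)$ phases, each on $O(L)$-bit numbers. Their bit complexity has therefore been quadratic in $L$ since Karmarkar. We remove one factor of $L$ at no polynomial cost in the dimension: linear programs can be solved exactly in $\tilde O(n^\omega L)$ expected bit operations. For entries of constant size, this lowers the best known bound from $n^{4.25+o(1)}$ to $n^{3.25+o(1)}$. The method also covers convex quadratic programs and monotone linear complementarity problems, and gives nearly linear dependence on $L$ for semidefinite programs.

## 1. Introduction

We count bit operations on a random access machine, and $\tilde O$ hides factors polylogarithmic in $n$ and $L$. Fix any $\omega>2$ such that $n\times n$ matrices over $\mathbb Q$ can be multiplied in $O(n^\omega)$ arithmetic operations. Every $\omega>9/4$ is admissible [O26, U26].

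For an integer matrix $A$, let $\Delta(A)\ge1$ be the largest absolute value of a minor, counting the empty minor. A *$p$-bit number* is an integer multiple of $2^{-p}$ of absolute value at most $2^p$.

### Previous results

Karmarkar [K84] solved linear programs with $O(n^{3.5}L)$ operations on $O(L)$-bit numbers. The number of operations was later reduced in [V90, CLS19, B20, JSWZ21], among others. Song [S26] recently reached $\tilde O(n^\omega L)$ operations for every $\omega$, in exact real arithmetic. For monotone linear complementarity problems, the classical bound is $O(n^3L)$ arithmetic operations [KMY89].

The best general bit bound we know is due to Ghadiri, Peng and Vempala [GPV23]:
$$\tilde O\Big(\big(n^\omega+n^{2.5-\alpha/2}+n^{13/6}\big)\,\log\frac{\kappa R}{\epsilon r}\,\log\frac{R}{\epsilon r}\Big).$$
Here $\alpha\ge1/2$ is the dual exponent [U26], $\kappa$ is the condition number, $r$ and $R$ are inner and outer radii, and $\epsilon$ is the accuracy. For an exact solution both logarithms have order $L$, which gives $n^{9/4+o(1)}L^2$ up to logarithms.

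Other approaches do not close this gap:

- The recent strongly polynomial algorithms have operation counts independent of $L$, but with dimension exponent 50 [LTF26].
- Iterative refinement [GS20] assumes a limited-precision LP oracle for the original matrix.
- The bounds of [VWW20, B+21] give improvements only for tall programs.

### New results

**Theorem 1 (linear programming).** Let $A,b,c$ be integral, where $A$ has at most $n$ rows and $n$ columns. Put
$$L=\big\lceil\log_2\big(2n\,\Delta(A)(1+\|b\|_\infty+\|c\|_\infty)\big)\big\rceil .$$
A Las Vegas algorithm solves $\min\{c^Tx:Ax\ge b,\ x\ge0\}$ in $\tilde O(n^\omega L)$ expected bit operations. It returns an exact primal-dual optimum or a certificate of infeasibility or unboundedness.

For $k$-bit entries, $L=O(n(k+\log n))$. The bound is then $\tilde O(n^{\omega+1}k)$, in place of $\tilde O(n^{\omega+2}k^2)$.

**Theorem 2 (monotone complementarity).** Let $M\in\mathbb Z^{n\times n}$ satisfy $M+M^T\succeq0$, let $q\in\mathbb Z^n$, and put $L=n+\lceil\log_2(\Delta(M)(1+\|q\|_\infty))\rceil$. In $\tilde O(n^\omega L)$ expected bit operations, a Las Vegas algorithm finds an exact solution of
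$$x\ge0,\qquad Mx+q\ge0,\qquad x^T(Mx+q)=0,$$
or reports that none exists.

Through the KKT conditions, Theorem 2 solves convex quadratic programs exactly.

For the last theorem, let $E$ be the space of symmetric $n\times n$ matrices with a fixed block-diagonal pattern, and let $N=\dim E$. We use the trace inner product and the Frobenius norm. In the *diagonal case*, $E=\mathbb R^n$ and $X\succeq0$ means entrywise nonnegativity.

**Theorem 3 (high accuracy).** Consider
$$\min\{f(X):\mathcal AX=b,\ X\succeq0\},$$
where $f$ is a convex quadratic on $E$ and there are $O(N)$ equations. Suppose that the data are $L$-bit numbers, $L\ge\log_2 n$, and some optimal solution has norm at most $2^L$. Then one can compute $X\succeq0$ with
$$\|\mathcal AX-b\|\le2^{-L},\qquad f(X)\le\mathrm{OPT}+2^{-L}$$
in

* $\tilde O(n^\omega L)$ expected bit operations in the diagonal case;
* $\tilde O(\sqrt n\,N^\omega L)$ bit operations, deterministically, in general.

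The semidefinite programming bounds we know, such as [dKV16, H+22], use order $L$ iterations and give at least quadratic dependence on $L$ in the bit model. Our proofs also give deterministic versions of Theorem 2 and of the $k$-bit LP bound, at an extra factor of $\sqrt n$.

### The idea and its sources

We start from the error-adjustment vector of Dexter, Chowdhury, Avron and Drineas [DCAD22], which goes back to Monteiro and O'Neal [MO03]. An inexact linear solve makes an iterate infeasible. A correction vector restores exact feasibility and moves the error into the centrality equation, where it does little harm.

We apply this idea to errors in the problem itself. It shows that, after scaling, a stretch of the central path that reduces the gap by a factor $2^{-\ell}$ is determined, to constant relative accuracy, by a matrix with $O(\ell+\log n)$-bit entries. This holds however badly the original problem is conditioned.

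We then split the stretch in two and follow each half with a shorter matrix. This is the pattern of the Knuth–Schönhage half-GCD algorithm [Sc71] and of quasi-linear lattice reduction [NSV11]. Short substitutes for rescaled subspaces also appear in [LTF26].

At the leaves of the recursion we use Song's coordinate method [S26]. Section 5 gives a self-contained analysis, because we need that method for nonsymmetric monotone matrices and in finite precision.

## 2. Preliminaries

Assume $n\ge2$. Let $\ell_0$ be the least even integer with $2^{\ell_0}\ge512n^2$. Throughout, $\ell\ge\ell_0$.

We use three standard facts.

* **(F1)** Arithmetic to $p$ bits costs $\tilde O(p)$ bit operations. So does recovering a fraction from a $p$-bit approximation by continued fractions [Sc71].
* **(F2)** Let $H$ be an $N\times N$ matrix with $p$-bit entries, where $p\ge\log N$ and $\|H^{-1}\|\le2^p$. Then $H^{-1}$ can be computed to error $2^{-p}$ in $\tilde O(N^\omega p)$ bit operations [DDH07; GPV23, §1.1]. Exact products of $p$-bit matrices cost the same.
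* **(F3)** The function $d(X,Y)=\|\log(Y^{-1/2}XY^{-1/2})\|$ is a metric on positive definite matrices. It is invariant under $X\mapsto GXG^T$ for invertible $G$ [Bh07, Ch. 6].

Linear maps on $E$ carry the operator norm and are stored in the coordinates $X_{ij}$, $i\le j$. These coordinates distort norms by at most $\sqrt2$. We write $I$ for the identity matrix in $E$ and $\mathrm{Id}$ for the identity map.

A linear map $M:E\to E$ is *monotone* if $\langle U,MU\rangle\ge0$ for all $U$. Put $J_M=(\mathrm{Id}+M)^{-1}$. Expanding $\|U\pm MU\|^2$ gives
$$\|J_M\|\le1,\qquad\|\mathrm{Id}-J_M\|\le1,\qquad\|2J_M-\mathrm{Id}\|\le1. \tag{1}$$
The resolvent identity then gives $\|J_M-J_{M'}\|\le\|M-M'\|$ for monotone $M,M'$.

Call $(X,S)$ *feasible* for $M$ if $S-I=M(X-I)$. For $0<\mu\le1$, the *center* $X_M(\mu)$ is the $X\succ0$ for which $(X,\mu X^{-1})$ is feasible. With $S=\mu X^{-1}$, the inequality $\langle X-I,S-I\rangle\ge0$ gives
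$$\operatorname{tr}X+\operatorname{tr}S\le(1+\mu)n,\qquad\text{so}\qquad \frac{\mu}{2n}I\preceq X\preceq2nI. \tag{2}$$

Centers exist for all $\mu\in(0,1]$. Indeed, $X_M(1)=I$. The set of $\mu$ with a center is closed in $(0,1]$ by (2). It is open by the implicit function theorem, since $U\mapsto MU+\mu X^{-1}UX^{-1}$ is strictly monotone and hence invertible. Uniqueness follows from the proof of Lemma 4 with $V=0$.

## 3. Error adjustment and compression

**Lemma 4 (error adjustment).** Let $M$ be monotone, $X\succ0$ and $S=\mu X^{-1}$. Put
$$V=J_M(X+S-2I)-(X-I).$$
If $4n\|V\|\le\mu$, then $d(X,X_M(\mu))\le4n\|V\|/\mu$.

*Proof.* Let $W=X+S-2I$. Then
$$X+V-I=J_MW,\qquad S-V-I=W-J_MW=MJ_MW.$$
So the adjusted pair $(X+V,S-V)$ is exactly feasible.

Let $X_*=X_M(\mu)$, $S_*=\mu X_*^{-1}$ and $Z=X_*^{-1/2}XX_*^{-1/2}$. Define $D\ge0$ by $D^2=\operatorname{tr}(Z+Z^{-1}-2I)$. Then $\langle X-X_*,S-S_*\rangle=-\mu D^2$. Monotonicity, applied to the two feasible pairs, gives
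$$0\le\langle X-X_*+V,\ S-S_*-V\rangle\le-\mu D^2+\|V\|\big(\|X-X_*\|+\|S-S_*\|\big).$$

For $z>0$ and $a=|z^{1/2}-z^{-1/2}|$, both $|z-1|$ and $|z^{-1}-1|$ are at most $a+a^2$. Hence $\|Z-I\|$ and $\|Z^{-1}-I\|$ are at most $D+D^2$. Also,
$$X-X_*=X_*^{1/2}(Z-I)X_*^{1/2},\qquad S-S_*=S_*^{1/2}(Z^{-1}-I)S_*^{1/2}.$$
By (2), we obtain $\mu D^2\le2n\|V\|(D+D^2)$. Since $2n\|V\|\le\mu/2$, this gives $D\le4n\|V\|/\mu$. Finally, $d(X,X_*)\le D$ because $\log^2z\le z+z^{-1}-2$. ∎

**Corollary 5.** Let $M,M'$ be monotone, and put $\gamma=16n^2\|J_M-J_{M'}\|/\mu$. If $\gamma\le1$, then $d(X_M(\mu),X_{M'}(\mu))\le\gamma$.

*Proof.* Apply Lemma 4 to $X=X_{M'}(\mu)$. Here $X-I=J_{M'}W$, so $V=(J_M-J_{M'})W$. By (2), $\|W\|\le4n$. ∎

Neither the norm nor the condition number of $M$ appears in this bound. We may therefore replace $M$ by a matrix with short entries.

**Lemma 6 (compression).** There is an absolute constant $C_0\ge1$ with the following property. Given a monotone $M$ with $p$-bit entries, one can compute in $\tilde O(N^\omega(p+\ell))$ bit operations a monotone $\widehat M$ with $C_0\ell$-bit entries such that
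$$d\big(X_M(2^{-\ell}),X_{\widehat M}(2^{-\ell})\big)\le1/32.$$

*Proof.* Put $\delta=2^{-2\ell-2}$, and take the Yosida approximation
$$M_\delta=M(\mathrm{Id}+\delta M)^{-1}=(\mathrm{Id}-J_{\delta M})/\delta .$$
It is monotone: if $U=Y+\delta MY$, then $\langle U,M_\delta U\rangle=\langle Y+\delta MY,MY\rangle\ge0$. By (1), $\|M_\delta\|\le1/\delta$. Direct calculation gives
$$J_{M_\delta}-J_M=\frac{\delta}{1+\delta}\,(\mathrm{Id}-J_{(1+\delta)M})(\mathrm{Id}-J_M),$$
which has norm at most $\delta$.

Using (F2), compute $M_1$ with $\|M_1-M_\delta\|\le\delta$, on a dyadic grid of spacing $\Theta(\delta/N)$. Set $\widehat M=M_1+\delta\,\mathrm{Id}$. This map is monotone. Its entries have $O(\ell)$ bits, with a constant independent of $p$. Also $\|J_{\widehat M}-J_M\|\le3\delta\le2^{-2\ell}$. Corollary 5 bounds the distance between the centers by $16n^22^{-\ell}\le1/32$. ∎

## 4. Recursion on the precision

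In the next two lemmas, $M$ is monotone. The map $M$, the path parameters and the given points have $O(\ell)$-bit entries.

**Lemma 7 (refinement).** Let $\mu\in[2^{-\ell},1]$, and let $c$ be a constant. Given $X$ with $d(X,X_M(\mu))\le1/4$, one can compute an $O(\ell)$-bit point within distance $2^{-c\ell}$ of $X_M(\mu)$ in $\tilde O(N^\omega\ell)$ bit operations.

*Proof.* The Newton iterate $X^+$ solves
$$\mu(2X^{-1}-X^{-1}X^+X^{-1})-I=M(X^+-I).$$
Write $X_*=X_M(\mu)$ and $t=d(X,X_*)$. Put
$$Z=X^{-1/2}X_*X^{-1/2},\qquad B=X^{-1/2}(X^+-X_*)X^{-1/2}.$$
Subtracting the equation for $X_*$ gives
$$\mu(2I-Z-Z^{-1}-B)=X^{1/2}\,M(X^{1/2}BX^{1/2})\,X^{1/2}.$$
The right side has nonnegative inner product with $B$. Therefore
$$\|B\|\le\|Z+Z^{-1}-2I\|\le1.01t^2.$$
Since $Z\succeq e^{-1/4}I$, we get $\|Z^{-1/2}BZ^{-1/2}\|\le1.3t^2$. Hence $X^+\succ0$ and $d(X^+,X_*)\le1.5t^2$.

By (2), the map $U\mapsto MU+\mu X^{-1}UX^{-1}$ and its inverse have norm $2^{O(\ell)}$. By (F2), each iterate can therefore be computed to within distance $2^{-c\ell}/10$ at cost $\tilde O(N^\omega\ell)$. Quadratic convergence shows that $O(\log\ell)$ iterations suffice. By (2), the output can be rounded to $O((c+1)\ell)$ bits, regardless of the input length. ∎

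**Lemma 8 (restart).** Let $\mu_1,\mu_2\in[2^{-\ell},1]$ be powers of two. Given a point within distance $1/4$ of $X_M(\mu_1)$, one can compute in $\tilde O(N^\omega\ell)$ bit operations a block-diagonal $G$ and a monotone $M'$, both with $O(\ell)$-bit entries, such that
$$d(U,X_{M'}(\mu_2))\le\tfrac18\quad\Longrightarrow\quad d(GUG^T,X_M(\mu_1\mu_2))\le\tfrac14 .$$

*Proof.* Let $Y=X_M(\mu_1)$. For block-diagonal $G$, define the monotone map
$$M_G(U)=\mu_1^{-1}\,G^T\,M(GUG^T)\,G .$$
If $G_*G_*^T=Y$, then
$$X_M(\mu_1\mu_2)=G_*\,X_{M_{G_*}}(\mu_2)\,G_*^T. \tag{3}$$
To see this, subtract the two center equations for $M$ to get $\mu_1\mu_2X^{-1}-\mu_1Y^{-1}=M(X-Y)$, and substitute $X=G_*UG_*^T$.

Let $\eta=2^{-c\ell}$ for a large constant $c$. By Lemma 7 and ordinary Cholesky factorization of each block, compute an $O(\ell)$-bit $G$ with $d(GG^T,Y)\le\eta$. The factorization takes $O(N^{3/2})$ operations at precision $O(\ell)$. Compute $M'=M_G$ exactly, as a product of three $N\times N$ matrices.

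For the analysis, put $K=(G^{-1}YG^{-T})^{1/2}$, $G_*=GK$ and $U_*=X_{M_{G_*}}(\mu_2)$. Then $G_*G_*^T=Y$ and $\|K-I\|\le\eta$. By (2), both $\|M_G-M_{G_*}\|$ and $d(U_*,KU_*K)$ are at most $2^{O(\ell)}\eta$, with a constant independent of $c$. For large $c$, Corollary 5 therefore yields
$$d(X_{M'}(\mu_2),KU_*K)\le\tfrac1{16}+\tfrac1{16}.$$
By (3), $X_M(\mu_1\mu_2)=G(KU_*K)G^T$. The claim follows from (F3). ∎

**Proposition 9.** Let $\ell=2^j\ell_0$, and let $M$ be monotone with $C_0\ell$-bit entries. An $O(\ell)$-bit point within distance $1/16$ of $X_M(2^{-\ell})$ can be computed deterministically in $\tilde O(\sqrt n\,N^\omega\ell)$ bit operations. In the diagonal case, $\tilde O(n^\omega\ell)$ expected bit operations suffice.

*Proof.* Call the procedure $\mathrm{Path}(M,\ell)$. To compute $\mathrm{Path}(M,2\ell)$:

1. Compress $M$ by Lemma 6 and call $\mathrm{Path}(\widehat M,\ell)$. The result is within $3/32$ of $X_M(2^{-\ell})$.
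2. Apply Lemma 8 to $M$ with $\mu_1=\mu_2=2^{-\ell}$, obtaining $G$ and $M'$.
3. Compress $M'$ and let $U=\mathrm{Path}(\widehat{M'},\ell)$. This point is within $3/32$ of $X_{M'}(2^{-\ell})$.
4. Now $GUG^T$ is within $1/4$ of $X_M(2^{-2\ell})$. Refine it by Lemma 7.

Compression restores the same constant $C_0$ at every level, so the hidden constants do not grow with the depth. The cost satisfies
$$T(2\ell)\le2T(\ell)+\tilde O(N^\omega\ell),$$
and hence
$$T(\ell)\le\tilde O(N^\omega\ell)+(\ell/\ell_0)\,T(\ell_0).$$
It remains to bound the cost of a leaf.

*General leaves.* Differentiate the center equation with respect to $\log\mu$. With $B=X^{-1/2}\dot XX^{-1/2}$, we get $\mu(I-B)=X^{1/2}M(\dot X)X^{1/2}$. Monotonicity gives $\|B\|\le\sqrt n$, and $\|B\|$ is the speed of the path in the metric $d$. Thus
$$d(X_M(\mu),X_M(\mu'))\le\sqrt n\,|\log(\mu/\mu')|.$$
Starting from $I$, we reach $\mu=2^{-\ell_0}$ with $O(\sqrt n\,\ell_0)$ applications of Lemma 7. So $T(\ell_0)=\tilde O(\sqrt nN^\omega)$.

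*Diagonal leaves.* For $k=0,\dots,\ell_0/2-1$, apply Lemma 8 to the leaf's matrix with $\mu_1=4^{-k}$ and $\mu_2=1/4$, and find $U$ by Proposition 10 below. Refine the last point by Lemma 7. The expected cost is $\tilde O(n^\omega)$. ∎

## 5. Reducing the gap by a factor of four

**Proposition 10.** In the diagonal case, let $M$ be monotone with $O(\log n)$-bit entries. A Las Vegas algorithm finds an $O(\log n)$-bit $x$ with $d(x,X_M(1/4))\le1/8$ in $\tilde O(n^\omega)$ expected bit operations.

The fixed-point formulation, the Bregman potential, and the use of coordinate updates with exact $\ell_2$ sampling follow Song [S26].

### 5.1 A potential

For $\theta\in(-\pi/2,\pi/2)^n$, define coordinatewise
$$v=\tan\theta,\qquad\psi=\sec\theta,\qquad x=(\psi+v)/2,\qquad s=(\psi-v)/2.$$
This parametrizes the positive pairs with $x_is_i=1/4$. Put
$$R=2J_M-\mathrm{Id},\qquad F=R(\psi-2\cdot\mathbf 1)-v.$$
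Then $F=2V$, where $V$ is the adjustment vector of Lemma 4. Consequently,
$$\|F\|\le1/(128n)\quad\Longrightarrow\quad d(x,X_M(1/4))\le1/16. \tag{4}$$

Stars denote values at the center. There $F=0$, and $\|\psi^*\|_1\le5n/4$ by (2). Define
$$\Phi(\theta)=\sum_i\int_{\theta_i^*}^{\theta_i}(\tan t-v_i^*)\,dt,
\qquad
g=\begin{cases}F&\text{if }\|\psi\|_1\le5n,\\-\sin\theta&\text{otherwise.}\end{cases}$$

**Lemma 11.** $\langle g,v^*-v\rangle\ge(\|g\|^2+\Phi)/8$. For $g=F$ this holds at every $\theta$. For $g=-\sin\theta$ it holds whenever $\|\psi\|_1\ge4n$.

*Proof.* Put $u_i=\theta_i-\theta_i^*\in(-\pi,\pi)$. Since $\tan$ is increasing,
$$\Phi\le\sum_iu_i(v_i-v_i^*)=\sum_i\psi_i\psi_i^*\,u_i\sin u_i. \tag{5}$$
We have $F+v-v^*=R(\psi-\psi^*)$ and $\|R\|\le1$. Squaring gives
$$2\langle F,v^*-v\rangle-\|F\|^2\ \ge\ \|v-v^*\|^2-\|\psi-\psi^*\|^2=\sum_i2\psi_i\psi_i^*(1-\cos u_i).$$
The last sum is at least $\Phi$, because $u\sin u\le2(1-\cos u)$ for $|u|<\pi$. This proves the first case.

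For the second case, let $P=\|\psi\|_1\ge4n$. Convexity of $\sqrt{1+v^2}$ gives $\langle\sin\theta,v-v^*\rangle\ge P-5n/4$. By (5),
$$\|g\|^2+\Phi\le n+\pi(P+5n/4)\le8(P-5n/4).\qquad∎$$

### 5.2 The random process

Start at $\theta=0$, and put $\varepsilon=1/(700n^2)$. Each *tick* selects at most one coordinate. Coordinate $i$ is selected with *type A* with probability $\varepsilon\psi_i^2$, and with *type B* with probability $\varepsilon g_i^2$. In either case, add to $\theta_i$ the amount
$$\delta_i=\frac{g_i}{16(\psi_i^2+g_i^2)}.$$

Since $|\delta_i|\le\cos\theta_i/32$, the point stays in the domain and $\psi_i$ grows by a factor of at most $32/31$. When $\|\psi\|_1>5n$, the update does not increase $|\theta_i|$. Thus $\|\psi\|_1\le6n$ at all times. Also $\|g\|\le2\|\psi\|$, so
$$\varepsilon(\|\psi\|^2+4\|g\|^2)\le612/700. \tag{6}$$
In particular, the probabilities are valid.

By Taylor's theorem, an update changes $\Phi$ by at most $\delta_i(v_i-v_i^*)+\psi_i^2\delta_i^2$. Lemma 11 gives
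$$\mathbb E[\Phi^+-\Phi\mid\theta]\le\varepsilon\Big(\frac{\langle g,v-v^*\rangle}{16}+\frac{\|g\|^2}{256}\Big)\le-\frac{\varepsilon}{256}\big(\|g\|^2+\Phi\big). \tag{7}$$

Initially $\Phi\le2n$, by (5). Run $\tau=\lceil Cn^2\log n\rceil$ ticks. Summing (7) gives
$$\mathbb E\sum_{\text{ticks}}\varepsilon\|g\|^2=O(n). \tag{8}$$
Iterating (7) makes the final value of $\mathbb E\Phi$ smaller than any prescribed inverse polynomial in $n$, provided $C$ is large.

We have $\Phi\ge\|\theta-\theta^*\|^2/2$. Between $\theta_i$ and $\theta_i^*$, both $\tan$ and $\sec$ are $36n^2$-Lipschitz, so $\|F\|\le72n^2\|\theta-\theta^*\|$. By Markov's inequality, the final point satisfies $\|F\|\le1/(400n)$ with probability at least $0.9$.

**Precision.** Store $\theta$ on a dyadic grid of spacing $\zeta=2^{-c\ell_0}$. Compute $R$ once to accuracy $\zeta$ by (F2). Use fixed roundings of $\tan$, $\sec$ and $\sin$ to the same accuracy. Compute $F$, $g$ and the selection probabilities exactly from these rounded values, and round each step toward zero.

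On the region $\|\psi\|_1\le7n$, all these functions and their derivatives are bounded by $n^{O(1)}$ within each of the two cases. Lemma 11 tolerates an inexact test between the cases. Thus (7) gains only an additive error $n^{O(1)}\zeta$. For large $c$ this is negligible over $\tau$ ticks, and all the conclusions above hold. From now on, "the process" means this rounded process.

### 5.3 Implementation in $\tilde O(n^2)$ bit operations

Type A selections take $\tilde O(1)$ per tick, using a binary tree of partial sums. The same is true of type B selections when $g=-\sin\theta$. Two tasks remain.

**Evaluating $F_i$ at a selected coordinate.** For each row $i$, store its most recently computed value of $(R\psi)_i$ and the copy of $\psi$ used for it. Keep the coordinates in a list ordered by their latest selection. When $i$ is selected, scan this list and update only the terms selected since the previous selection of $i$. The first selections of all rows cost $O(n^2)$ operations in total.

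For a dyadic interval $\mathcal T$ of ticks, let $K_{\mathcal T}$ be the number of distinct coordinates selected in it. Charge two consecutive selections of $i$ to the smallest dyadic interval containing both. They lie on opposite sides of its midpoint. Hence each coordinate charges a given $\mathcal T$ at most once, at cost $O(K_{\mathcal T})$. The total cost is
$$\tilde O\Big(n^2+\sum_{\mathcal T}K_{\mathcal T}^2\Big).$$

Suppose that $\mathcal T$ has $k$ ticks. At its start, at most $6\sqrt k$ coordinates have $\psi_i>n/\sqrt k$. Each of the other coordinates keeps its value until it is selected. In any tick, the conditional probability that one of them receives its first selection in $\mathcal T$, with type A, is at most
$$\varepsilon\cdot(n/\sqrt k)\cdot6n\le k^{-1/2}.$$
Therefore
$$K_{\mathcal T}\le6\sqrt k+A_{\mathcal T}+\min(n,B_{\mathcal T}),$$
where $A_{\mathcal T}$ is stochastically dominated by $\mathrm{Bin}(k,k^{-1/2})$ and $B_{\mathcal T}$ counts the type B selections in $\mathcal T$. It follows that $\mathbb EK_{\mathcal T}^2=O(k+n\,\mathbb EB_{\mathcal T})$. Summing over all dyadic intervals and using (8) gives $O((\tau+n^2)\log\tau)=\tilde O(n^2)$.

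**Type B selection when $g=F$.** Place the coordinates at the leaves of a complete binary tree of height $H=\lceil\log_2n\rceil$, padding with zeros. For a node $a$, let $F_a$ be the restriction of $F$ to the leaves below $a$.

Draw a random sign matrix $\Pi$ with $O(\log^3n)$ rows and $n$ columns. Let $\Pi_a$ and $R_a$ be the columns of $\Pi$ and the rows of $R$ below $a$. Precompute all products $\Pi_aR_a$ from the leaves upward, at cost $\tilde O(n^2)$. Then any $\Pi_aF_a$ can be evaluated in $\tilde O(n)$. The root vector $\Pi F$ can be maintained in $\tilde O(1)$ per tick.

For any fixed state, the Johnson–Lindenstrauss lemma for sign matrices [A03] shows that a fixed rational multiple $w_a$ of $\|\Pi_aF_a\|^2$ satisfies
$$\|F_a\|^2\le w_a\le(1+1/H)\|F_a\|^2\quad\text{for all }a, \tag{9}$$
except with probability $1/(10\tau)$. At the leaves we use the exact value $w_i=F_i^2$.

Put $\widehat w_a=(1+1/H)^{\mathrm{height}(a)}w_a$. Under (9), the weight $\widehat w_a$ is at least the sum of the weights of the children of $a$, and $\widehat w_{\rm root}\le4\|F\|^2$.

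Enter the root with probability $\varepsilon\widehat w_{\rm root}$, disjointly from the type A selections. This is possible by (6). From a node $a$, move to a child $a'$ with probability $\widehat w_{a'}/\widehat w_a$, and otherwise end the tick. The probabilities telescope, so leaf $i$ is reached with probability exactly $\varepsilon F_i^2$. By (8), the expected number of descents is $O(n)$. Each costs $\tilde O(n)$.

As long as (9) holds, the transition law is that of the process, which does not depend on $\Pi$. So the probability of reaching a state that violates (9) equals the probability that an independent run of the process reaches such a state. By a union bound, this is at most $0.1$.

**Completing the proof of Proposition 10.** Abort a run if it meets invalid probabilities or exceeds ten times the expected cost bound above. At the end, compute $F$ directly, and accept if its computed norm is at most $1/(200n)$. A run is accepted with probability at least $1/2$. By (4), every accepted point is correct, including after $x$ is rounded. Repeat until a run is accepted. Computing $R$ costs $\tilde O(n^\omega)$, and the rest costs $\tilde O(n^2)$ in expectation. ∎

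## 6. From centers to solutions

Write $\mathrm{LCP}(M,q)$ for the problem
$$X\succeq0,\qquad MX+q\succeq0,\qquad\langle X,MX+q\rangle=0.$$
It is a standard fact that this problem has a unique solution when $M$ is strongly monotone.

**Lemma 12.** Let $M,q$ have $L$-bit entries, where $L\ge\log_2n$. Suppose that $\langle U,MU\rangle\ge2^{-L}\|U\|^2$ for all $U$. Within the bounds of Theorem 3, one can compute $X\succeq0$ with $\|X-X_*\|\le2^{-L}$, where $X_*$ solves $\mathrm{LCP}(M,q)$.

*Proof.* Complementarity gives $\|X_*\|\le2^L\|q\|$. Choose powers of two $\lambda,\sigma\in[1,2^{O(L)}]$ with $\lambda\ge2^L\|q\|$ and $\sigma\ge\|q+\lambda M(I)\|$. Put
$$r=(\sigma I-q-\lambda M(I))/\lambda\succeq0.$$
On $E\oplus\mathbb R$, define
$$\bar M(X,t)=(MX+t\,r,\ -\langle r,X\rangle),\qquad\bar q=(q,\ \sigma+\lambda\langle r,I\rangle).$$
The map $\bar M$ is monotone, and $\bar M(\lambda I)+\bar q=\sigma I$. The point $\bar X_*=(X_*,0)$ solves $\mathrm{LCP}(\bar M,\bar q)$, because its last slack is $\sigma+\langle r,\lambda I-X_*\rangle\ge0$. Denote its slack by $\bar S_*$.

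Let $\bar X=(X,t)=\lambda X_{(\lambda/\sigma)\bar M}(\mu)$. Its slack is $\bar S=\bar M\bar X+\bar q=\lambda\sigma\mu\bar X^{-1}$. Hence
$$2^{-L}\|X-X_*\|^2\le\langle\bar X-\bar X_*,\bar S-\bar S_*\rangle\le\langle\bar X,\bar S\rangle=(n+1)\lambda\sigma\mu .$$
Take $\mu=2^{-\ell}$, where $\ell=2^j\ell_0$ is $O(L)$ and sufficiently large. Apply Proposition 9 and then Lemma 7. ∎

### Proof of Theorem 3

Put $\delta=2^{-3L}$, and minimize
$$f(X)+\tfrac\delta2\|X\|^2+\tfrac\rho2\|\mathcal AX-b\|^2$$
over $X\succeq0$. Comparison with the assumed optimal solution shows that the minimum is at most $\mathrm{OPT}+2^{-L-1}$. So the minimizer satisfies $f(X)\le\mathrm{OPT}+2^{-L-1}$.

The sum of the first two terms is always at least $f(0)-\|\nabla f(0)\|^2/(2\delta)$. The minimizer therefore satisfies $\rho\|\mathcal AX-b\|^2\le2^{O(L)}$, with a bound independent of $\rho$. Choose $\rho=2^{O(L)}$ so that the residual is at most $2^{-L-1}$.

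The optimality conditions form a strongly monotone LCP with $O(L)$-bit data. Apply Lemma 12 with a sufficiently large constant multiple of $L$. ∎

### Proof of Theorem 2

For $t>0$, let $x(t)$ solve $\mathrm{LCP}(M+t\,\mathrm{Id},q)$. Put $\delta=2^{-cL}$, and let $B$ be the support of $x(\delta)$. Define
$$y_B(t)=-(M_{BB}+t\,\mathrm{Id})^{-1}q_B,\qquad y_i(t)=0\quad(i\notin B).$$
Then $y(\delta)=x(\delta)$.

By Cramer's rule, every coordinate of $y(t)$ and of its slack is a ratio of integer polynomials, with common denominator $\det(M_{BB}+t\,\mathrm{Id})$. Expanding in minors of $M$ bounds all coefficients by some $\Gamma=2^{O(L)}$ that is independent of $c$.

A nonzero polynomial of this kind, with lowest term $at^k$, equals $at^k(1+\xi)$ with $|\xi|\le2\Gamma t$ for $0<t\le1/2$. If $\delta\le1/(8\Gamma)$, all signs are therefore constant on $(0,\delta]$. Thus $y(t)=x(t)$ on that interval.

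Suppose that $\mathrm{LCP}(M,q)$ has a solution $x^\circ$. Complementarity and monotonicity give $t\langle x(t)-x^\circ,x(t)\rangle\le0$, so $\|x(t)\|\le\|x^\circ\|$. The rational function $x(t)$ then has a limit $x(0)$, and this limit solves the LCP.

By the expansion above, the coordinates of $x(0)$ have a common denominator at most $\Gamma$ and numerators at most $\Gamma$. Moreover, $\|x(\delta)-x(0)\|_\infty\le8\Gamma^2\delta$.

For large $c$, Lemma 12 approximates $x(0)$ to within $1/(4\Gamma^2)$, and (F1) recovers it exactly. Compute the common denominator, rejecting if any size bound is exceeded, and verify the LCP conditions in $\tilde O(n^2L)$ bit operations. If recovery or verification fails, no solution exists. ∎

### Proof of Theorem 1

Theorem 2 already gives the result with $n+L$ in place of $L$. We remove the additive $n$ by the standard isolation argument.

By LP duality, exactly one of the following systems has a nonnegative solution:

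* $Ax\ge b,\ A^Ty\le c,\ c^Tx\le b^Ty$;
* $A^Ty\le0,\ b^Ty=1$;
* $Ax\ge b,\ Ar\ge0,\ c^Tr=-1$.

After adding slack variables, each has the form $Bz=h$, $z\ge0$, with at most $m=O(n)$ rows and columns. The minors of $B$ and the entries of $h$ are bounded by some $\Gamma=2^{O(L)}$.

Consider the feasible system. Each vertex has a common denominator at most $\Gamma$ and numerators at most $m\Gamma^2$. So each coordinate takes at most $2m\Gamma^3$ values over all vertices.

Choose $w$ uniformly from $\{1,\dots,4m^2\Gamma^3\}^m$, and minimize $w^Tz$. With the other weights fixed, the optimal value is a concave piecewise linear function of $w_i$. Its slopes are vertex values of $z_i$, so it has fewer than $2m\Gamma^3$ breakpoints. Optimal vertices can disagree in coordinate $i$ only at a breakpoint. The optimal face is bounded because $w>0$. By a union bound, the optimum is unique with probability at least $1/2$.

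Theorem 3, with a large constant multiple of $L$, finds $z\ge0$ that violates $Bz=h$ and $w^Tz\le\mathrm{OPT}$ by at most $\eta=2^{-cL}$. We now use the sensitivity theorem of [CGST86]. It states that if $C$ is integral with at most $m$ columns, the system $Cz'\le e$ is feasible, and $Cz\le e+\eta\mathbf 1$, then some feasible $z'$ satisfies $\|z-z'\|_\infty\le m\Delta(C)\eta$.

Here $\Delta(C)=2^{O(L)}$, independently of $c$. For large $c$, (F1) therefore recovers the unique optimal vertex from $z$. Verify its feasibility exactly, as in the proof of Theorem 2.

Run this procedure on all three systems, and repeat until one returns a verified point. The cost bound also holds on the infeasible systems, because the LCP in the proof of Theorem 3 is always strongly monotone. The expected number of rounds is at most two. ∎
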